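\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\S{\Sigma}
\def\T{\mathcal{T}}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\kk{\kappa}
\def\Proj{\mathrm{Proj}}
\def\ML{\mathcal{ML}}
\def\tr{\operatorname{tr}}
\def\ct{\operatorname{ct}}
\def\Ext{\operatorname{Ext}}
\def\Gr{\operatorname{Gr}}
\def\gr{\operatorname{gr}}
\def\tw{\operatorname{tw}}
\def\pf{\noindent{\bf Proof.} }

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{center}
{\bf TOTALLY GEODESIC EMBEDDINGS FOR THE\\ WEIL-PETERSSON METRIC}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent A complex submanifold of Teichm\"uller space that is totally geodesic for the Weil-Petersson metric is shown to be totally geodesic for the Teichm\"uller metric and, in dimension at least 3, to come from a covering of hyperbolic orbifolds. This classifies Weil-Petersson embeddings between Teichm\"uller spaces outside low complexity. The bound on the dimension is sharp: we prove that the flex locus in $\mathcal M_{1,3}$ is totally geodesic for the Weil-Petersson metric.
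\end{abstract}

\section{Introduction and main results}

The pants graph of a surface $\S$ is a coarse model for the Teichm\"uller space $\T(\S)$ with its Weil-Petersson metric \cite{brock}, and a rigidity theorem for one of them usually suggests a theorem for the other. For instance, Margalit's description \cite{margalit} of the automorphisms of the pants graph has the following counterpart, due to Masur-Wolf and Brock-Margalit.

\begin{theorem}[\cite{mw,bm}]
Every Weil-Petersson isometry of $\T(\S)$ is induced by a homeomorphism of $\S$.
\end{theorem}

Aramayona \cite{aramayona} passed from automorphisms to embeddings, showing that outside low complexity an embedding of one pants graph in another comes from an inclusion of surfaces. Our first aim is to take the same step for the Weil-Petersson metric. Inclusions of subsurfaces now lead to the boundary strata of Teichm\"uller space. Embeddings into the space itself are provided by coverings: if $f:\S_2\to\S_1$ has degree $d$, then the pullback map $f^*:\T(\S_1)\to\T(\S_2)$ multiplies distances by $\sqrt d$. Write $\kk(\S)$ for the complex dimension of $\T(\S)$.

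\begin{thma}
Let $\S_1,\S_2$ be connected oriented surfaces of finite type, with $\kk(\S_1)\ge3$. Suppose $\Phi:\T(\S_1)\to\T(\S_2)$ multiplies all Weil-Petersson distances by the same positive constant. Then, up to an orientation-reversing mapping class of $\S_1$, we have $\Phi=f^*$ for a finite unbranched covering $f:\S_2\to\S_1$. If $\S_1$ is closed of genus 2, then $f$ is instead an orbifold covering of the hyperelliptic quotient of $\S_1$.
\end{thma}

The map $\Phi$ is not assumed to be holomorphic or equivariant. The theorem will follow from a result about submanifolds, in which no second surface is given in advance. By a {\em Weil-Petersson submanifold} we mean a closed, connected, complex submanifold of $\T(\S)$, of positive dimension, that is totally geodesic for the Weil-Petersson metric. Every germ of a totally geodesic complex submanifold extends to one, so the hypothesis below is really a local one.

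\begin{thmb}
Let $N\subset\T(\S)$ be a Weil-Petersson submanifold.
\begin{enumerate}
\item[(1)] The Teichm\"uller disc through any two points of $N$ lies in $N$.
\item[(2)] If $\dim_\CC N\ge3$, then $N=f^*\T(O)$ for some hyperbolic orbifold $O$ and some orbifold covering $f:\S\to O$.
\end{enumerate}
\end{thmb}

Conversely, every locus as in (2) is a Weil-Petersson submanifold. We will deduce in Corollary \ref{finite} that all Weil-Petersson submanifolds, of any dimension, cover algebraic subvarieties of moduli space, and that each moduli space contains only finitely many of these.

One might expect coverings to account for the low-dimensional examples too. Serv\'an \cite{servan}, following suggestions of McMullen, asked whether there is a Weil-Petersson totally geodesic subvariety that is not a covering construction. He also asked whether the exceptional Teichm\"uller totally geodesic surfaces of \cite{mmw,emmw} are examples, and whether a subvariety that is totally geodesic for both metrics must be a covering construction. The first of those surfaces is the {\em flex locus} of McMullen-Mukamel-Wright \cite{mmw}, which does not come from any covering, branched or not.

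\begin{thmc}
The flex locus $F\subset\mathcal M_{1,3}$ is totally geodesic for the Weil-Petersson metric. An irreducible component of its preimage in Teichm\"uller space is given by the equations
\[\ell(\beta_1)=\ell(\beta_2)=\ell(\beta_3),\]
where $\ell$ is hyperbolic length and the curves $\beta_j$ surround the sides of an embedded triangle whose vertices are the three punctures.
\end{thmc}

This answers the first question positively and the third negatively, and shows that Theorem B(2) fails in dimension 2. We do not obtain a complete list in dimensions 1 and 2; in particular, we do not decide the cases of the other surfaces of \cite{emmw}.

\bigskip

\noindent{\bf Remark.} For the Teichm\"uller metric, holomorphic isometric embeddings were classified by Benirschke-Serv\'an \cite{bs}. Wright \cite{wright2} proved algebraicity and finiteness of totally geodesic submanifolds of dimension at least 2, and Jia \cite{jia} has recently shown that those of dimension at least 3 come from branched coverings. These coverings may have different local degrees at the points of one fibre, which Theorem B(2) forbids. For the Weil-Petersson metric, the earlier results known to us assume algebraicity. Serv\'an \cite{servan} proved that totally geodesic subvarieties are locally rigid. Hu-Zuo \cite{hz} proved that there are finitely many totally geodesic algebraic curves, and characterised Teichm\"uller curves by a holomorphic splitting.

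\bigskip

Section \ref{defs} fixes notation. In Section \ref{discs} we consider the holomorphic discs in $\T(\S)$ defined by harmonic maps, and prove the key fact that a Weil-Petersson submanifold contains many of them. At high energy these discs converge to Teichm\"uller discs, and the first correction term detects ramification. This gives Theorem B in Section \ref{proofB}. Finiteness is deduced in Section \ref{apps}, and Theorem A in Section \ref{proofA}. The proof of Theorem C, in Section \ref{proofC}, uses earthquakes and grafting and depends only on Section \ref{defs}.

\section{Definitions and basic results}\label{defs}

\subsection{Surfaces and orbifolds.}

Let $\S$ be a connected oriented surface of genus $g$ with $n$ punctures, with $\kk(\S)=3g-3+n\ge1$. For $X\in\T(\S)$, let $\overline X=X\cup P$ be the compactification, $K$ its canonical bundle, and $\rho|dz|^2$ the hyperbolic metric of $X$. The cotangent space at $X$ is $Q(X)=H^0(\overline X,K^2(P))$. It is paired with Beltrami differentials by $\int q\mu$, and carries the Weil-Petersson product
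\[\langle\varphi,q\rangle=\int_X\varphi\,\bar q/\rho .\]
We set $\|q\|_1=\int|q|$ and $\|q\|_\infty=\sup|q|/\rho$. The point of $\T(\S)$ defined by a Beltrami differential $\mu$ with $\|\mu\|_\infty<1$ is written $X^\mu$. The {\em Teichm\"uller disc} of $q\ne0$ is $\zeta\mapsto X^{\zeta\bar q/|q|}$, for $|\zeta|<1$.

An {\em orbifold} $O$ will be an oriented surface of finite type with finitely many cone points, of orders at least 2, and with negative orbifold Euler characteristic. Removing the cone points gives a surface $O^\circ$. As a complex manifold $\T(O)=\T(O^\circ)$, but its Weil-Petersson metric is defined using the hyperbolic metric of the orbifold.

An {\em orbifold covering} $f:\S\to O$ is a finite branched covering whose local degree at each point equals the order of the image point. It is a local isometry of the hyperbolic metrics. Hence $f^*:\T(O)\to\T(\S)$ is a homothety onto a closed complex submanifold, which we call an {\em orbifold locus}. There are countably many orbifold loci in $\T(\S)$.

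\subsection{Projective structures.}

Let $\sigma_F(X)$ be the Fuchsian projective structure on $X$. The Schwarzian derivative makes the spaces $\Proj_X=\sigma_F(X)+Q(X)$ into a holomorphic affine bundle $\Proj\to\T(\S)$, modelled on the cotangent bundle. Simultaneous uniformisation with a fixed second surface gives a holomorphic section. The section $\sigma_F$ is not holomorphic: there is a constant $c_0\ne0$ such that
\begin{equation}\label{dbar}
\bar\partial\sigma_F(\bar v)=c_0\,q\qquad\text{for } v=[\bar q/\rho].
\end{equation}
In other words, $\bar\partial\sigma_F$ is a multiple of the Weil-Petersson metric; see \cite{kahler}.

\subsection{Totally geodesic submanifolds.}

The Weil-Petersson metric is K\"ahler and real-analytic, and $\exp_X$ is a diffeomorphism from a star-shaped domain onto $\T(\S)$ by \cite{wolpert1}. Given a germ at $X$ of a totally geodesic complex submanifold, the exponential of its tangent space is therefore a closed, connected, real-analytic submanifold. By analytic continuation it is a Weil-Petersson submanifold.

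For any complex submanifold $N$ and $X\in N$, write
\[Q(X)=V_X\oplus W_X,\]
where $W_X$ is the annihilator of $T_XN$ and $V_X$ is its orthogonal complement. Thus $T_XN=\{[\bar q/\rho]:q\in V_X\}$.

\begin{lemma}\label{split}
A complex submanifold $N$ is totally geodesic if and only if $V$ is a holomorphic subbundle. In that case, $\sigma_F$ defines a holomorphic section of the quotient bundle $\Proj|_N/V$.
\end{lemma}

\pf The Levi-Civita connection is the Chern connection, and the holomorphic subbundle $W$ is parallel exactly when its orthogonal complement is holomorphic. The second assertion follows from (\ref{dbar}). $\square$

\bigskip

For an orbifold locus we have $V=f^*Q(O^\circ)$, so these loci are Weil-Petersson submanifolds.

\section{Some discs in Teichm\"uller space}\label{discs}

\subsection{Harmonic discs.}

The next lemma is the familiar description of harmonic diffeomorphisms by their Hopf differentials \cite{wolf,wan}. We recall the proof, to cover punctures and the dependence on parameters.

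\begin{lemma}\label{bochner}
For each $q\in Q(X)$ there is a unique metric $e^u|dz|^2$, comparable to $\rho|dz|^2$, with
\begin{equation}\label{gauss}
2u_{z\bar z}=e^u-|q|^2e^{-u}.
\end{equation}
It satisfies $\rho\le e^u\le(1+\|q\|_\infty)\rho$. The Beltrami differential $\mu_q=\bar qe^{-u}$ has $\|\mu_q\|_\infty<1$, and $t\mapsto\mu_{tq}$ is real-analytic from $\RR$ to $L^\infty$. For $|\zeta|=1$, the metric $e^u|dz+\zeta\mu_q\,d\bar z|^2$ is complete and hyperbolic.
\end{lemma}

\pf Writing $e^u=\rho e^h$, the equation becomes
\[\Delta_\rho h=2e^h-2(|q|/\rho)^2e^{-h}-2.\]
The constants $0$ and $\log(1+\|q\|_\infty)$ are a subsolution and a supersolution, and the right-hand side is strictly increasing in $h$. This gives a unique bounded solution. The linearised operator is $\Delta_\rho$ minus a function bounded below by 2, so it is invertible on the spaces of bounded invariant H\"older functions on the universal cover. Analyticity follows from the implicit function theorem.

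Let $q\ne0$. The function $v=-\log|\mu_q|$ tends to $+\infty$ at the zeros of $q$ and at the punctures, and satisfies $\Delta v=4\sinh v$ in the flat metric $|q|$. By the strong maximum principle its minimum is positive.

Finally, for $|\zeta|=1$ the coframe $\theta=e^{u/2}(dz+\zeta\mu_q\,d\bar z)$ satisfies $d\theta=-\alpha\wedge\theta$, where $\alpha=(\partial u-\bar\partial u)/2$. Equation (\ref{gauss}) says that $d\alpha=-\theta\wedge\bar\theta/2$, so the curvature is $-1$. Completeness follows from the bounds above. $\square$

\bigskip

We call $\zeta\mapsto X^{\zeta\mu_q}$, defined for $|\zeta|<1/\|\mu_q\|_\infty$, the {\em harmonic disc} of $q$. For closed surfaces these discs, and their lifts below, are the complex landslides of Bonsante-Mondello-Schlenker \cite{bms}. We need to know the behaviour of the lift at the centre.

\begin{lemma}[Lifting harmonic discs]\label{lift}
There is a meromorphic section $\sigma(\zeta)$ of $\Proj$ along the harmonic disc of $q$ that agrees with $\sigma_F$ for $|\zeta|=1$. It is holomorphic for $\zeta\neq0$, and has at most a simple pole at $0$, with residue $-q/2$.
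\end{lemma}

\pf Put $\mu=\mu_q$, lift it to the upper half-plane, and extend it by zero. Let $w=w_\zeta(z)$ be the normalised solution of $w_{\bar z}=\zeta\mu w_z$, so $w_0(z)=z$. On the upper half-plane it is smooth in $z$ and, together with its derivatives, holomorphic in $\zeta$. The coordinate $w$ defines a holomorphic section $\sigma_0$ of $\Proj$.

Let $|\zeta|=1$, and write the hyperbolic metric of Lemma \ref{bochner} as $e^\eta|dw|^2$. Then $\sigma_F-\sigma_0=(\eta_{ww}-\eta_w^2/2)\,dw^2$. In the coordinate $z$, the area form of this metric has density $J=e^u(1-|\mu|^2)$, and $\partial/\partial w$ is the vector field
\[\xi=\frac{e^u\,\partial_z-\zeta^{-1}q\,\partial_{\bar z}}{J\,w_z}.\]
Now $\eta_w$ is the divergence of $\xi$. Using $q_{\bar z}=0$, $w_{z\bar z}=\zeta(\mu w_z)_z$ and $\mu_z=-\mu u_z$, we find that it equals
\[p=\frac1J\Big(\partial_z\frac{e^u}{w_z}+\frac{q\,(\mu w_z)_z}{w_z^2}\Big)=\frac{u_z}{w_z}-\frac{w_{zz}}{w_z^2}.\]
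These formulas define $\xi$ and $p$ for all $\zeta\ne0$, and $p$ is holomorphic at $\zeta=0$, with value $u_z$. Thus $s=\xi p-p^2/2$ is holomorphic in $\zeta\neq0$, with at most a simple pole at $0$. By (\ref{gauss}) the residue is $-q\,u_{z\bar z}/J=-q/2$.

It remains to see that $s\,dw^2$ belongs to $Q(X^{\zeta\mu})$. Choose a holomorphic frame $e_1,\dots,e_\kk$ of $Q$ along the disc, and regard its coefficients in the coordinate $w$ as functions of $(\zeta,z)$. The determinant of the values of $s,e_1,\dots,e_\kk$ at any $\kk+1$ points $z$ vanishes for $|\zeta|=1$, hence for all $\zeta\neq0$. So $s$ is a combination of the $e_i$, with meromorphic coefficients by Cramer's rule. Set $\sigma=\sigma_0+s\,dw^2$. $\square$

\bigskip

The following lemma is the key step. It is a uniqueness statement for small discs with boundary on a totally real submanifold, in the spirit of \cite{donaldson}.

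\begin{lemma}[Invariance]\label{key}
Let $N$ be a Weil-Petersson submanifold, $X\in N$ and $q\in V_X$. Then the harmonic disc of $q$ lies in $N$. In particular, $\int\psi\mu_q=0$ for all $\psi\in W_X$.
\end{lemma}

\pf By Lemma \ref{split} there are holomorphic coordinates $(a,b)$ centred at $X$ in which $N=\{b=0\}$, and $V$ is spanned along $N$ by the $da_i$. For a local holomorphic section $\sigma_0$ of $\Proj$, write
\[\sigma_F-\sigma_0=\sum\alpha_i\,da_i+\sum\beta_j\,db_j.\]
The functions $\beta_j(a,0)$ are holomorphic, again by Lemma \ref{split}. After adding a holomorphic 1-form to $\sigma_0$, we may thus assume that $\beta(a,0)=0$ and that $\partial\beta/\partial b$ vanishes at $X$. By (\ref{dbar}), the matrix $c_0^{-1}\partial\beta/\partial\bar b$ is Hermitian and positive definite at $X$. Hence there are $\epsilon>0$ and a neighbourhood of $X$ on which
\begin{equation}\label{positive}
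\mathrm{Re}\Big(c_0^{-1}\sum\beta_jb_j\Big)\ge\epsilon|b|^2 .
\end{equation}

If $q$ is small, the part $|\zeta|\le1$ of its harmonic disc lies in this neighbourhood. Let $\tilde\beta_j(\zeta)$ be the coefficient of $db_j$ in $\sigma(\zeta)-\sigma_0$. It has no pole, because the residue $-q/2$ lies in $V_X$. So $\sum\tilde\beta_j(\zeta)b_j(\zeta)$ is holomorphic and vanishes at $0$, and its mean over the unit circle is zero. On that circle $\tilde\beta_j=\beta_j$. By (\ref{positive}), $b$ vanishes on the circle, and hence on the disc.

For general $q$, the map $(t,\zeta)\mapsto X^{\zeta\mu_{tq}}$ is real-analytic and takes values in $N$ for small $t$. Since $N$ is a closed analytic submanifold, it does so for all $t$. The last assertion follows by differentiating at $\zeta=0$. $\square$

\subsection{High energy.}

Let $q\ne0$ and $x\in\overline X$. Set $m_x=2+\mathrm{ord}_x\,q\geq1$, so that the flat metric $|q|$ has cone angle $\pi m_x$ at $x$, and set
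\[\varepsilon_x=1-4/m_x^2\quad\text{if }x\in X,\qquad\qquad \varepsilon_x=1\quad\text{if }x\in P.\]
There is a coordinate $z$ at $x$, unique up to scale, in which $q$ is a constant multiple of $z^{m_x-2}dz^2$. We write $\ct_x$ for the constant term of a Laurent series in this coordinate.

\begin{lemma}[Two identities]\label{identities}
Suppose $\psi\in Q(X)$ satisfies $\int\psi\mu_{tq}=0$ for all $t>0$. Then
\[\int_X\psi\,\frac{\bar q}{|q|}=0\qquad\text{and}\qquad\sum_{x\in\overline X}m_x\varepsilon_x\ct_x(\psi/q)=0 .\]
Moreover, for any $q\neq 0$ we have $\mu_{tq}\to\bar q/|q|$ almost everywhere as $t\to\infty$.
\end{lemma}

\pf Write $\mu_{tq}=e^{-v}\bar q/|q|$, so that $v>0$ and $\Delta v=4t\sinh v$ in the metric $|q|$. On a compact set avoiding the zeros and punctures, $v$ is bounded independently of $t\ge1$, by Lemma \ref{bochner}. Since $\Delta v\ge4tv$, comparison on small discs gives $v=O(e^{-c\sqrt t})$ there, and interior estimates give the same for $\nabla v$ (compare \cite{minsky}). This proves the last assertion and the first identity. Subtracting, we obtain
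\begin{equation}\label{difference}
\int_X(\psi/q)\,(1-e^{-v})\,|q|=0 .
\end{equation}

Choose disjoint flat discs $D_x$ centred at the zeros and punctures. The integral outside them is $O(e^{-c\sqrt t})$. If $R$ is a rotation of $D_x$, then $|v-v\circ R|$ is bounded and subharmonic on $D_x-\{x\}$, so it is $O(e^{-c\sqrt t})$ throughout. With an error of the same size we may therefore replace $1-e^{-v}$ by its circular mean, and (\ref{difference}) becomes
\[\sum_x\ct_x(\psi/q)\int_{D_x}(1-e^{-v})\,|q|=O(e^{-c\sqrt t}).\]
It is now enough to show that $t\int_{D_x}(1-e^{-v})|q|\to\pi m_x\varepsilon_x/4$.

Use flat polar coordinates $(r,\theta)$, where $\theta$ has period $\pi m$ and $m=m_x$. Put $a=2-4/m$ if $x\in X$, and $a=2$ if $x\in P$. For fixed $t$, as $r\to0$ we have
\[rv_r\to-a,\qquad v_\theta\to0,\qquad r^2e^v\to0 .\]
For $x\in X$ this holds because $u$ is smooth. For $x\in P$ it follows from the form of the hyperbolic cusp, since $u-\log\rho$ and its hyperbolic gradient are bounded. Apply the divergence theorem to $\Delta v=4t\sinh v$ and to the Pohozaev identity
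\[\mathrm{div}\Big(rv_r\nabla v-\big(\tfrac12|\nabla v|^2+4t(\cosh v-1)\big)\,r\partial_r\Big)=-8t(\cosh v-1).\]
The terms on $\partial D_x$ tend to zero as $t\to\infty$, so
\[t\int_{D_x}\sinh v\;|q|\to\frac{\pi ma}4,\qquad t\int_{D_x}(\cosh v-1)\,|q|\to\frac{\pi ma^2}{16}.\]
The difference of the integrands is $1-e^{-v}$, and $a-a^2/4=\varepsilon_x$. $\square$

\section{Proof of Theorem B}\label{proofB}

Let $X\in N$ and $0\ne q\in V_X$. For $|\zeta|<1$, the points $X^{\zeta\mu_{tq}}$ lie in $N$ by Lemma \ref{key}. By Lemma \ref{identities} and the continuity of quasiconformal maps under bounded pointwise convergence, they tend to $X^{\zeta\bar q/|q|}$. So the Teichm\"uller disc of $q$ lies in $N$.

Teichm\"uller's homeomorphism from the unit ball of $Q(X)$ onto $\T(\S)$ thus sends the unit ball of $V_X$ to a closed subset of $N$. By invariance of domain this subset is also open, so it is all of $N$. This proves part (1).

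We turn to part (2), and assume $\dim N\ge3$. Fix $X\in N$ and write $V,W$ for $V_X,W_X$. The linear system $V$ defines a map $\overline X\to\PP(V^*)$. Let $Y$ be the normalisation of its image, $f:\overline X\to Y$ the induced map, and $d$ the degree of $f$. Let $\mathcal L$ be the hyperplane bundle on $Y$; its degree $\delta$ is at least 2. If $B=\sum B_x\,x$ is the base divisor of $V$, then $K^2(P)\cong f^*\mathcal L\,(B)$, and so
\begin{equation}\label{degree}
2(2g-2+n)=d\delta+\deg B+n .
\end{equation}
For an effective divisor $Z$ on $\overline X$, Serre duality gives
\begin{equation}\label{serre}
\mathrm{coker}\big(Q(X)\to H^0(Z,K^2(P)|_Z)\big)\cong H^0(\overline X,K^{-1}(Z-P))^* .
\end{equation}
We show in three steps that $f$ is an orbifold covering. The first two use only the first identity of Lemma \ref{identities}, and their arguments appear in essence in Jia's work \cite{jia}. The third is specific to the Weil-Petersson metric.

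\medskip

\noindent{\bf Claim I.} {\em For $0\ne q\in V$ and $\psi\in W$, the measure $\nu=(\psi/q)|q|$ satisfies $f_*\nu=0$.}

\smallskip

\noindent{\em Proof.} Let $y=q'/q$ be non-constant, with $q'\in V$. The first identity, applied to $q'-aq$, reads
\[\int\frac{\overline{y-a}}{|y-a|}\,d\nu=0\qquad\text{for all }a\in\CC.\]
The Fourier transform of the kernel $\bar y/|y|$ is smooth and nowhere zero away from the origin. So the Fourier transform of the finite measure $y_*\nu$ vanishes, and $y_*\nu=0$. Hence the image of $\nu$ in the affine chart $\{q\ne0\}$ of $\PP(V^*)$ has zero projection under every linear function, and its Fourier transform vanishes too. The claim follows, because $Y\to\PP(V^*)$ is injective off a finite set. $\diamond$

\medskip

Write $\tr$ for the sum of a function over the fibres of $f$.

\medskip

\noindent{\bf Claim II.} {\em For $0\ne q\in V$, the metric $|q|$ is pulled back from $Y$. The projection of $Q(X)$ onto $V$ along $W$ is $\varphi\mapsto d^{-1}q\tr(\varphi/q)$.}

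\smallskip

\noindent{\em Proof.} The second statement follows from the first and Claim I. It suffices to prove the first for a single $q$, since ratios of elements of $V$ are functions on $Y$.

Over a small generic disc in $Y$, with coordinate $y$, write the $d$ branches of $q$ as $\omega_j(y)^2dy^2$, and those of $\varphi\in Q(X)$ as $\varphi_j(y)\,dy^2$. Let $\Lambda\subset\CC^d$ be the span of all the vectors $\omega(y)=(\omega_j(y))_j$, and put $\mathrm{ev}_y(\varphi)=(\varphi_j(y)/\omega_j(y))_j$. Then $\mathrm{ev}_y(V)=\CC\,\omega(y)$.

For $\psi\in W$, Claim I says that the Hermitian product of $\mathrm{ev}_y(\psi)$ and $\omega(y')$ vanishes when $y=y'$. It is holomorphic in $(y,\bar y')$, so it vanishes identically. Thus $\mathrm{ev}_y(W)\perp\Lambda$. We will check that $\Lambda\subset\mathrm{ev}_y(Q(X))$, which then forces $\Lambda=\CC\,\omega(y)$.

By (\ref{degree}) and (\ref{serre}), $\mathrm{ev}_y$ is onto unless $n=0$, $B=0$, $\delta=2$ and the fibres of $f$ are canonical divisors. In that case $Y=\PP^1$, $V=H^0(Y,\mathcal L)$, and the image of $\mathrm{ev}_y$ is a hyperplane. We may take $q=\omega^2$, where $\omega$ is a holomorphic 1-form whose divisor is a fibre, and take the $\omega_j$ to be its branches. Let $\omega'$ be a holomorphic 1-form whose divisor is the fibre over $y$. The residue theorem for $\varphi/\omega'$ shows that the hyperplane consists of the vectors with sum zero. It contains $\Lambda$, since the trace of $\omega$ is a holomorphic 1-form on $\PP^1$.

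So the ratios $\omega_j/\omega_1$ are constant. The quotients $|\omega_j|^2/\sum_l|\omega_l|^2$ then define a locally constant function on the complement of a finite set in $X$. It is constant, hence equal to $1/d$. $\diamond$

\medskip

\noindent{\bf Claim III.} {\em Each fibre of $f$ either consists of punctures, or contains no puncture and has the same local degree at all its points.}

\smallskip

\noindent{\em Proof.} Let $e_x$ be the local degree at $x$, and $\tr_x$ the sum over the $e_x$ sheets meeting at $x$. If the metric on $Y$ induced by $|q|$ has cone angle $\pi\theta_b$ at $b$, then $m_x=e_x\theta_b$ for all $x$ over $b$. If $z$ is the coordinate used to define $\ct_x$, then $|z|$ is a function of the flat distance to $b$. Consequently $y=z^{e_x}$ is a coordinate at $b$, independent of $x$ up to scale. Writing $\ct_b$ for the constant term in $y$, the second identity of Lemma \ref{identities} becomes
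\begin{equation}\label{fibres}
\sum_{b\in Y}\theta_b\sum_{f(x)=b}\varepsilon_x\ct_b\big(\tr_x(\psi/q)\big)=0\qquad(\psi\in W).
\end{equation}

Let $Y_0$ be the image of the base points and the punctures. Given $b\notin Y_0$, choose $q$ not vanishing at $b$ as a section of $\mathcal L$. Then $m_x=2$ on the fibre, so $e_x$ is constant there, which is the claim for $b$. It follows that $\varepsilon_x$ is constant on this fibre for every $q$. Since $\tr(\psi/q)=0$, the point $b$ contributes nothing to (\ref{fibres}).

We may now assume $Y_0\ne\emptyset$. Then $2g-2+n>d\delta/2$ by (\ref{degree}). By (\ref{serre}), restriction of $Q(X)$ to any divisor $f^*b$ is onto, and so is restriction to $f^*(b+b')$ if $\delta\ge4$.

Fix $q_0\in V$ not vanishing on $Y_0$ as a section of $\mathcal L$, and let $b\in Y_0$. At $x$ over $b$, the Laurent series of $\varphi/q_0$ starts with the term $z^{-B_x}$. Its first $e_x$ coefficients can be prescribed freely, and independently for the different $x$. Exactly one of these terms survives in $\tr_x(\varphi/q_0)$, where it gives the lowest term, a multiple of $y^{-\lfloor B_x/e_x\rfloor}$. But $\tr(\varphi/q_0)$ is always holomorphic at $b$, by Claim II. Hence $B_x<e_x$ for all $x$. So the functions $\tr_x(\varphi/q_0)$ are holomorphic at $b$, and their values there are arbitrary. Subtracting from $\varphi$ its projection to $V$, we obtain:
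\begin{quote}
$(*)$ As $\psi$ ranges over $W$, the vector $\big(\tr_x(\psi/q_0)(b)\big)_{f(x)=b}$ takes every value whose entries have sum zero.
\end{quote}

Next, $V$ separates any two points $b,b'$ of $Y_0$. If $\delta\ge4$, we can prescribe the values of $\tr(\varphi/q_0)$ at both, and apply Claim II. If $\delta\le3$, then either $Y$ is rational, or $Y$ is elliptic and $\delta=3$. So $\mathcal L$ is very ample, and $V=H^0(Y,\mathcal L)$ by Claim II.

For $q$ near $q_0$, the numbers $\theta_b$ and $\varepsilon_x$ over $Y_0$ do not depend on $q$, and (\ref{fibres}) reads
\[\sum_{b\in Y_0}\frac{c_b(\psi)}{(q/q_0)(b)}=0,\qquad\text{where}\quad c_b(\psi)=\theta_b\sum_{f(x)=b}\varepsilon_x\tr_x(\psi/q_0)(b).\]
The denominators are pairwise non-proportional linear functions of $q$, so their reciprocals are linearly independent. Thus $c_b(\psi)=0$ for all $b$ and $\psi$. By $(*)$, $\varepsilon_x$ is constant on each fibre. Finally, $\varepsilon_x$ equals 1 exactly at the punctures, and elsewhere it determines $m_x=e_x\theta_b$. $\diamond$

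\medskip

By Claim III, $f$ is an orbifold covering $X\to O$. It defines an orbifold locus $N_X$ through $X$. There are countably many orbifold loci, so by Baire's theorem one of them, say $N_0$, equals $N_X$ for a somewhere dense set of $X\in N$. By analytic continuation $N\subset N_0$.

At a point $X$ with $N_X=N_0$, this inclusion gives $V\subset f^*Q(O^\circ)$. For $\varphi\in f^*Q(O^\circ)$ and $0\ne q\in V$, the ratio $\varphi/q$ is then a function on $Y$, so $\varphi\in V$ by Claim II. Hence $N$ and $N_0$ have the same dimension, and $N=N_0$. $\square$

\section{A consequence of Theorem B}\label{apps}

We begin with a standard estimate, which will also be needed for Theorem A. Let $q$ be an integrable holomorphic quadratic differential on an orbifold. Suppose that its horizontal foliation, on the complement of the cone points, consists of maximal cylinders of circumferences $c_i$ and heights $h_i$. Suppose also that no core curve bounds a disc containing just two cone points of order 2. Multiplying all heights by $t$ gives a family $(X_t,q_t)$.

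\begin{lemma}[Long cylinders]\label{cylinders}
As $t\to\infty$, the hyperbolic lengths $\ell_i$ of the core curves and the Weil-Petersson norm of $q_t$ satisfy
\[\ell_i\sim\frac{\pi c_i}{th_i},\qquad\qquad\langle q_t,q_t\rangle\sim\frac{t^3}{2\pi^2}\sum c_ih_i^3 .\]
\end{lemma}

\pf The family is obtained by plumbing a fixed noded orbifold, whose components are hyperbolic by hypothesis. On a fixed flat neighbourhood of the critical graph, the hyperbolic metrics $\rho_t$ converge to that of the noded orbifold. This region contributes $O(1)$ to $\int|q_t|^2/\rho_t$.

On the $i$-th cylinder $\{0<y<th_i\}$, the Schwarz lemma bounds $\rho_t$ above by the complete hyperbolic metric of the cylinder, of density $(\pi/th_i)^2\sin^{-2}(\pi y/th_i)$. For a large constant $C$, the metric $\rho_t$ exceeds that of the longer cylinder $\{-C<y<th_i+C\}$ on the circles $y=1$ and $y=th_i-1$. By the maximum principle it does so between them. Both estimates follow from these bounds. $\square$

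\begin{corollary}\label{finite}
Every Weil-Petersson submanifold projects to a closed algebraic subvariety of $\mathcal M_{g,n}$, and for each $(g,n)$ only finitely many subvarieties arise. Those of dimension 1 are Teichm\"uller curves generated by square-tiled surfaces.
\end{corollary}

For submanifolds assumed to cover algebraic curves, the finiteness statement is the theorem of Hu-Zuo \cite{hz}.

\bigskip

\pf In dimension at least 2, combine Theorem B(1) with Wright's theorem \cite{wright2}, which gives algebraicity and finiteness for Teichm\"uller totally geodesic submanifolds.

In dimension 1, $N$ is the Teichm\"uller disc of a differential $q$ spanning $V_X$. We first show that, if $q$ is horizontally periodic, then all its horizontal cylinders have the same height. The velocity of the ray $X_t$ is $\pm[\bar q_t/|q_t|]/2t$. It is tangent to $N$, hence proportional to $[\bar q_t/\rho_t]$, so its Weil-Petersson norm is $\|q_t\|_1/(2t\langle q_t,q_t\rangle^{1/2})$. By Lemma \ref{cylinders}, the length of the ray beyond time $t$ is asymptotic to
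\[\pi\sqrt{2/t}\;\Big(\sum c_ih_i\Big)\Big(\sum c_ih_i^3\Big)^{-1/2}.\]
This length is at least the distance from $X_t$ to the stratum where the core curves are pinched. By \cite{wolpert2}, that distance is asymptotic to
\[\Big(2\pi\sum\ell_i\Big)^{1/2}\sim\pi\sqrt{2/t}\;\Big(\sum c_i/h_i\Big)^{1/2}.\]
So $(\sum c_ih_i)^2\ge(\sum c_ih_i^3)(\sum c_i/h_i)$. By the equality case of the Cauchy-Schwarz inequality, all the $h_i$ agree.

In each stratum of quadratic differentials, those whose Teichm\"uller discs are Weil-Petersson submanifolds form a closed $GL_2^+(\RR)$-invariant set. Pass to orientation double covers, marking the points over zeros and punctures. By Eskin-Mirzakhani-Mohammadi \cite{emm}, the set is a finite union of affine invariant submanifolds $\mathcal M$. By \cite[Section 8]{wright1}, each $\mathcal M$ contains a horizontally periodic surface whose twist space has dimension at least $\frac12\dim_\CC\mathcal M$. This means that the vector of heights can be varied in that many independent directions within $\mathcal M$.

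The heights must remain equal, so $\dim_\CC\mathcal M=2$ and $\mathcal M$ is a closed orbit. A surface in a closed orbit has two transverse periodic directions. Since the cylinders in each direction have equal heights, they cut the surface into congruent parallelograms. $\square$

\section{Proof of Theorem A}\label{proofA}

\begin{lemma}\label{holomorphic}
Suppose $\kk(\S_1)\ge2$ and that $\Phi:\T(\S_1)\to\T(\S_2)$ multiplies Weil-Petersson distances by a positive constant. Then $\Phi$ is holomorphic or antiholomorphic, and its image is a Weil-Petersson submanifold.
\end{lemma}

\pf The map $\Phi$ preserves geodesics and angles, so it is linear in normal coordinates. Thus it is a smooth totally geodesic embedding. We apply the curvature argument of Siu \cite{siu}, in the form given by Schumacher \cite{schumacher}.

For $v$ of type $(1,0)$, write $d\Phi(v)=Av+\overline{Bv}$, where $Av$ and $Bv$ are harmonic Beltrami differentials. As the source is K\"ahler, its curvature tensor vanishes on $(v,v',\bar v,\bar v')$. So the curvature tensor of the target vanishes on the images of these vectors. By the Tromba-Wolpert formula (see \cite{wolpert3}), this says that
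\[\iint G(z,z')\Big(\xi(z,z)\,\overline{\xi(z',z')}+|\xi(z,z')|^2\Big)\,dA(z)\,dA(z')=0,\]
where $\xi=Av\otimes\overline{Bv'}-Av'\otimes\overline{Bv}$ and $G$ is the kernel of $(2-\Delta)^{-1}$. This kernel is positive both pointwise and as an operator, so $\xi=0$.

If $Av\ne0$ and $Bv\ne0$ for some $v$, then every $d\Phi(v')$ is a multiple of $d\Phi(v)$, contradicting $\kk(\S_1)\ge2$. So at each point exactly one of $A,B$ vanishes, and by connectedness it is always the same one.

The image is therefore open in a Weil-Petersson submanifold, and it remains to see that it is closed. If $\Phi(X_j)$ converges, then $X_j$ is a Cauchy sequence along which the sectional curvatures are bounded. The holomorphic sectional curvature in the direction of the gradient of $\ell(\gamma)$ tends to $-\infty$ as $\ell(\gamma)\to0$, by \cite{wolpert3}. So the limit of $X_j$ in the completion lies in $\T(\S_1)$. $\square$

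\bigskip

\noindent{\bf Proof of Theorem A.} By Lemma \ref{holomorphic} we may assume $\Phi$ is holomorphic. By Theorem B its image is $f^*\T(O)$, for an orbifold covering $f:\S_2\to O$. Put $O_1=\S_1$. If $O_1$ or $O$ is the closed surface of genus 2, replace it by its hyperelliptic quotient.

We obtain a biholomorphic homothety $\T(O_1)\to\T(O)$. The dimension is at least 3, and neither $O_1^\circ$ nor $O^\circ$ is closed of genus 2. By the theorems of Royden and Earle-Kra (see \cite{em}), this map is induced by a homeomorphism $O_1^\circ\to O^\circ$. We may thus regard $O_1$ and $O$ as two ways of assigning orders in $\{2,3,\dots,\infty\}$ to the punctures of one surface. Their hyperbolic metrics satisfy
\[\int|q|^2/\rho_1=s\int|q|^2/\rho\]
for a constant $s$, every conformal structure and every $q$.

Since the complexity is at least 3, some essential simple closed curve does not bound a twice-punctured disc. Lemma \ref{cylinders}, applied to the one-cylinder differential with this core, gives $s=1$. The orders of $O_1$ are all $\infty$ or all 2. So, by the Schwarz lemma, either $\rho_1\ge\rho$ everywhere or $\rho_1\le\rho$ everywhere. As $s=1$, we conclude that $\rho_1=\rho$. Hence $O=O_1$ and $\Phi=f^*$. $\square$

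\bigskip

\noindent{\bf Remark.} If $\kk(\S_1)=2$, then $\Phi$ is still an isometric embedding for the Teichm\"uller metrics, so the classification of \cite{bs} applies to it. Indeed, holomorphic maps do not increase Teichm\"uller distance. This applies to $\Phi$ and, by Theorem B(1), to the restriction of $\Phi^{-1}$ to the Teichm\"uller disc through any two points of the image.

\section{Proof of Theorem C}\label{proofC}

In this section $\S$ is a torus with three punctures and $\T=\T(\S)$. We first show that the real submanifold defined by the equations of Theorem C is invariant under the monodromy of the flex locus. We then use grafting to identify it with a lift of the flex locus and to verify the criterion of Lemma \ref{split}.

\subsection{The flex locus and its monodromy.}

The flex locus $F$ is the closure of the set of pairs $(A,P)$ admitting a degree 3 map $A\to\PP^1$ whose fibres are linearly equivalent to $P$, and for which each point of $P$ is the residual point of a critical fibre. By \cite{mmw}, it is an irreducible algebraic surface, totally geodesic for the Teichm\"uller metric. Thus an irreducible component $\widetilde F$ of its preimage in $\T$ is a closed complex surface containing the Teichm\"uller disc through any two of its points.

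The differentials whose Teichm\"uller discs lie in $\widetilde F$ form a holomorphic vector bundle $U$ of rank 2 over $\widetilde F$ (see \cite{mmw,bs}). Let $W$ be the conormal bundle, as before. Since $q$ pairs non-trivially with $\bar q/|q|$, we have $Q=U\oplus W$. Our goal is to show that $U=V$.

Let $r(y)=y^3+py+s$, and let $A_{p,s}$ be the plane cubic
\[x^3-3x=r(y),\]
punctured at its three points with $x=-2$. Here $(p,s)$ ranges over the set $\mathcal R$ where $r+2$ and $r-2$ both have simple roots. The equation can be rewritten in either of the forms
\begin{equation}\label{factor}
(x-1)^2(x+2)=r+2,\qquad\qquad(x+1)^2(x-2)=r-2 .
\end{equation}
The first shows that the map $y$ exhibits $A_{p,s}$ as a point of $F$. The family is two-dimensional in moduli, since its stable limits as $(p,s)\to(0,2)$ have elliptic tails of every modulus. So it is dense in $F$.

Let $\Gamma$ be the monodromy group of the family; its elements may permute the punctures. It preserves a component $\widetilde F$. As $\mathcal R\to F$ is a dominant algebraic map, $\Gamma$ has finite index in the stabiliser of $\widetilde F$. Hence $\widetilde F/\Gamma$ maps properly to moduli space.

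Identify $\S$ with $A_{0,0}$. The function $x$ is a cyclic triple cover, branched over $x_1=-\sqrt3$, $x_2=0$ and $x_3=\sqrt3$, and the punctures lie over $x_0=-2$. Let $o_i$ be the point over $x_i$. A round circle enclosing only $x_2,x_3$ lifts to a curve $c$, which cuts $\S$ into a one-holed torus $H$ and a thrice-punctured disc $D$. A round circle enclosing only $x_1,x_2$ similarly gives $c'$, $H'$ and $D'$.

The segment $[x_0,x_1]$ lifts to three spokes joining $o_1$ to the punctures. Taken in pairs, they give the sides $a_1,a_2,a_3$ of a triangle in $D$, where $a_j$ misses the $j$-th puncture. The real segment from $x_3$ to $x_0$ through $\infty$ gives three spokes from $o_3$, and a triangle $b_1,b_2,b_3$ in $D'$. The segment $[x_2,x_3]$ lifts to a theta graph in $H$.

These nine edges cut $\S$ into three hexagons, one for each lift of $[x_1,x_2]$. The sides of the $j$-th hexagon are, in order: the two spokes forming $a_j$, a spoke to $o_3$, two edges of the theta graph, and a spoke from $o_3$. Let $\delta_j$ be the closed curve formed by those two edges. Then:
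\begin{enumerate}
\item[(i)] The curve $\delta_j$ passes through $o_3$, with the $j$-th spoke on one side and the other two on the other. On the latter side, $\delta_j$ and $a_j\cup b_j$ cobound an annulus with no puncture in its interior.
\item[(ii)] The arc $a_j$ and the curve $\delta_j$ have the same image under $y$.
\end{enumerate}
Here (i) is read off from the hexagon, since spokes and theta edges alternate around $o_3$. For (ii), by symmetry it suffices to consider the hexagon invariant under complex conjugation. Both images then consist of the segments joining $0$ to the two non-real cube roots of $-2$.

The polynomial defining $\CC^2-\mathcal R$ is monic in $s$. For small $p\ne0$ it has four simple roots, two near $2$ and two near $-2$. By the Zariski-van Kampen theorem, $\Gamma$ is generated by the local monodromy groups at $(0,2)$ and $(0,-2)$, transported along the real $s$-axis. As $s\to2$ the points $x_1,x_2$ collide at $-1$. As $s\to-2$ the points $x_2,x_3$ collide at $1$, and $x_1$ collides with $x_0$. From (\ref{factor}) we therefore obtain:
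\begin{enumerate}
\item[(iii)] The local monodromy at $(0,2)$ is supported in $H'$.
\item[(iv)] Near $(0,-2)$, the map $y$ identifies $D$ with a disc punctured at the roots of $r+2$, and $H$ with the double cover of that disc branched at the roots. The local monodromy is the braid group, acting on both at once. By (ii), the arc $a_j$ lifts to the curve $\delta_j$.
\end{enumerate}

\subsection{A length identity.}

For a closed curve $\delta$, put $\tau(\delta)=2\cosh(\ell(\delta)/2)$. For an arc $a$ joining two distinct punctures, let $\partial a$ be the curve surrounding it and put $\tau(a)=2\cosh(\ell(\partial a)/4)$. The curves in Theorem C are $\beta_j=\partial b_j$. Define
\begin{align*}
N'&=\{Y\in\T:\ \tau(b_1)=\tau(b_2)=\tau(b_3)\},\\
N''&=\{Y\in\T:\ \tau(a_j)=\tau(\delta_j)\text{ for }j=1,2,3\}.
\end{align*}

We use some classical facts about traces in $SL_2(\RR)$, for which see \cite{goldman}. If $M_1$, $M_2$ and $M_1M_2$ represent the ends of a pair of pants, then the product of their traces is negative. The numbers $t_j=\tau(\delta_j)$ identify the hyperbolic structures on $H$ with geodesic boundary with the cell
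\[\Omega=\{t\in(2,\infty)^3:\ t_1t_2t_3>t_1^2+t_2^2+t_3^2\},\]
and
\begin{equation}\label{fricke}
t_1t_2t_3-t_1^2-t_2^2-t_3^2=2\cosh(\ell(c)/2)-2 .
\end{equation}

The same statements hold for $D$, with $t_j=\tau(a_j)$. Indeed, the stabiliser of each parabolic point has a generator of the form
\[G_v(u)=u+\det(v,u)\,v,\]
where $v\in\RR^2$ is determined up to sign. Since $\tr G_vG_{v'}=2-\det(v,v')^2$, an arc whose ends correspond to $v,v'$ has $\tau=|\det(v,v')|$. Expanding the trace of a product of three generators gives (\ref{fricke}), with the sign fixed by the rule for pants. The three vectors, and so the structure on $D$, are recovered analytically from the $t_j$. The map to $\Omega$ is thus injective. It is proper because the $\partial a_j$ fill $D$, and hence it is onto.

It follows that $N'$ and $N''$ are closed real-analytic submanifolds of $\T$. Each is homeomorphic to $\Omega\times\RR\cong\RR^4$, being parametrised by a structure on the one-holed torus and a twist.

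\begin{lemma}\label{length}
We have $N'=N''$, and this submanifold is $\Gamma$-invariant.
\end{lemma}

\pf For the equality it suffices, by invariance of domain, to prove $N'\subset N''$. By symmetry we need only treat $j=3$. Take a point of $N'$, and write $a=\tau(a_3)$, $T=\tau(\delta_3)$, and $b>2$ for the common value of the $\tau(b_j)$.

Base the fundamental group at $o_3$, and represent $\delta_3$ by $M=\mathrm{diag}(\xi,\xi^{-1})$, with $\xi>1$. The spokes from $o_3$ determine parabolic points $z_i=r_i/s_i$, with vectors $v_i=(r_i,s_i)$ and generators $G_i=G_{v_i}$. By (i), we may arrange that
\[z_3<0<z_1<z_2<\xi^2z_1,\]
and that $a_3$ lifts to the geodesic from $z_2$ to $\xi^2z_1$. Choosing $v_1,v_2$ with positive entries, we have
\[b=r_2s_1-r_1s_2,\qquad a=\xi\, r_1s_2-\xi^{-1}r_2s_1 .\]
The three determinants $\det(v_i,v_j)$ have the same absolute value, and $z_3<0$. Hence $v_3=\pm(v_2-v_1)$. With $E_i=(\xi-\xi^{-1})|r_is_i|$, this gives
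\begin{equation}\label{first}
E_1+E_2+E_3=(\xi-\xi^{-1})(r_1s_2+r_2s_1)=2a+Tb .
\end{equation}

The complement of $\delta_3$ and the spokes from $o_3$ is an annulus. Its core $\gamma$ is obtained by pushing $\delta_3$ across the third puncture, so it is represented by one of $MG_3^{\pm1}$. These have traces $T\pm E_3$, and the rule for pants says that the correct one has negative trace. Thus $\tau(\gamma)=E_3-T$.

The curve $\gamma$ is also obtained by pushing $\delta_3$ across the other two punctures. So it is represented by $MG_1^\eta G_2^\eta$ or $MG_2^\eta G_1^\eta$, for some $\eta=\pm1$. For $i=1,2$ we have $\tr MG_i^\eta=T-\eta E_i$. The trace must be negative after the first push and positive after the second. Hence $\eta=1$ and $T-E_1-E_2<0$. Now
\begin{align*}
\tr MG_1G_2&=T-E_1-E_2+ab,\\
\tr MG_2G_1&=T-E_1-E_2-b\,(\xi\,r_2s_1-\xi^{-1}r_1s_2),
\end{align*}
and the second is negative. So $\tau(\gamma)$ equals the first.

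Comparing the two values of $\tau(\gamma)$ gives $E_1+E_2+E_3=2T+ab$. Together with (\ref{first}), this is $(b-2)(a-T)=0$. Thus $a=T$.

The group in (iii) fixes the $b_j$, so it preserves $N'$. A generator of the group in (iv) replaces one of the arcs $a_j$ by a new arc, and the corresponding curve $\delta_j$ by a new curve, and permutes the two triples in the same way. On both $D$ and $H$, the new value of $\tau$ is the other root of (\ref{fricke}), viewed as a quadratic in $t_j$. So this group preserves $N''$. $\square$

\subsection{Earthquakes.}

Let $\ML$ be the space of compactly supported measured laminations. For $\lambda\in\ML$, let $q_\lambda\in Q(X)$ be the differential with vertical foliation $\lambda$; the map $\lambda\mapsto q_\lambda$ is a homeomorphism. We use the following facts about extremal length, for which see \cite{gm}. We have $\Ext_X(\lambda)=\|q_\lambda\|_1$, and the differential of $\Ext(\lambda)$ is a fixed non-zero multiple of $\mathrm{Re}\,q_\lambda$. Also
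\begin{equation}\label{minsky}
i(\lambda,\nu)^2\le\Ext_X(\lambda)\Ext_X(\nu).
\end{equation}
The two foliations $\lambda,\nu$ of a non-zero differential determine its underlying point of $\T$, and $\Ext(\lambda)+\Ext(\nu)$ is a proper function on $\T$.

For $X\in\widetilde F$, set $L_X=\{\lambda:q_\lambda\in U_X\}$. This is a closed cone homeomorphic to $\RR^4$.

\begin{lemma}\label{cone}
The cone $L=L_X$ does not depend on $X$, and it lies in the closure of the set of multiples of curves in $\Gamma c'$. If $X\in\T$ carries a non-zero differential with both foliations in $L$, then $X\in\widetilde F$.
\end{lemma}

\pf Let $X\in\widetilde F$. By Kerckhoff-Masur-Smillie \cite{kms}, a dense set of $\lambda\in L_X$ are filling and uniquely ergodic, and define Teichm\"uller rays that return to a compact part of moduli space at arbitrarily large times. For such $\lambda$, choose points $X_j$ on the ray that stay in a compact subset of $\widetilde F/\Gamma$ and have $\Ext_{X_j}(\lambda)\to0$.

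There are $g_j\in\Gamma$ with $\Ext_{X_j}(g_jc')$ bounded. Then $i(g_jc',\lambda)\to0$ by (\ref{minsky}), so $g_jc'$ converges projectively to $\lambda$. Similarly, for $X'\in\widetilde F$, the geodesic from $X'$ to $X_j$ contracts some $\lambda_j\in L_{X'}$ with $\Ext_{X'}(\lambda_j)=1$. Again $i(\lambda_j,\lambda)\to0$, so $\lambda\in L_{X'}$. Taking closures proves the first sentence.

Now let $\lambda,\nu\in L$ be the foliations of a differential on $X\in\T$. Let $X'$ minimise $\Ext(\lambda)+\Ext(\nu)$ on $\widetilde F$. At $X'$ we have $q_\lambda+q_\nu\in U\cap W=0$. So $\lambda,\nu$ are the foliations of a differential on $X'$, and $X=X'$. $\square$

\bigskip

Twisting along $c'$ preserves $N'$. By Lemmas \ref{length} and \ref{cone} and continuity, so do the left and right earthquakes along every $\nu\in L$. Fix $Y_0\in N'$. The earthquake map $\nu\mapsto\tw_\nu Y_0$ is a homeomorphism $\ML\to\T$ (see \cite{kerckhoff,quakes}). By invariance of domain,
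\begin{equation}\label{quake}
N'=\{\tw_\nu Y_0:\nu\in L\}.
\end{equation}
We will also use the standard estimate (see \cite{bsch})
\begin{equation}\label{estimate}
|\ell_{\tw_\nu Y_0}(\gamma)-i(\nu,\gamma)|\le\ell_{Y_0}(\gamma)\qquad(\gamma\in\ML).
\end{equation}

\subsection{Grafting.}

We recall three facts about grafting on surfaces of finite type; see \cite{kt}, \cite[Section 2]{quakes} and \cite{sw}.

\begin{enumerate}
\item[(G1)] Grafting $(\lambda,Y)\mapsto\Gr_\lambda Y$ is a homeomorphism $\ML\times\T\to\Proj$. Holonomy is a local biholomorphism from $\Proj$ to the variety of characters that are parabolic at the punctures. The holonomy of $\Gr_\lambda Y$ is obtained by analytically continuing the earthquake path $t\mapsto\tw_{t\lambda}Y$ to imaginary time.

\item[(G2)] (Scannell-Wolf.) Let $\gr_\lambda Y\in\T$ be the point underlying $\Gr_\lambda Y$. For each $\lambda$, the map $\gr_\lambda$ is a homeomorphism of $\T$.

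\item[(G3)] The {\em Thurston metric} $\rho_\sigma$ of $\sigma=\Gr_\lambda Y$ is the infimum of the hyperbolic metrics of the round discs in the universal cover. Its area is $2\pi|\chi(\S)|+\ell_Y(\lambda)$. Every curve $\gamma$ has $\rho_\sigma$-length at least $\ell_Y(\gamma)$ and at least $i(\lambda,\gamma)$.
\end{enumerate}
If $\varphi=\sigma-\sigma_F$, then, for a universal constant $C$,
\begin{equation}\label{nehari}
\tfrac23|\varphi|\le\rho_\sigma\le C(1+\|\varphi\|_\infty)\,\rho .
\end{equation}
The first inequality is Nehari's bound for the Fuchsian chart, which is univalent on each round disc. The second follows from Nehari's univalence criterion on small hyperbolic balls, together with Koebe's theorem.

Consider the set
\[E=\{\Gr_\lambda Y:\lambda\in L,\ Y\in N'\}\subset\Proj .\]
By (G1) it is a closed topological submanifold of real dimension 8. We claim that it is a complex analytic set. The manifold $N'$ is connected and defined by trace equations, so its Zariski closure $Z$ in the character variety is irreducible of complex dimension 4. Earthquakes along $L$ preserve $N'$. So, by (G1), $E$ lies in the preimage of $Z$, which is an analytic set of pure dimension 4. By invariance of domain, $E$ meets the regular part of this set in an open and closed subset. That subset is dense in $E$, as the singular part has real dimension at most 6. Hence $E$ is a union of irreducible components, as claimed.

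Write $E_X=E\cap\Proj_X$. The next lemma describes these fibres at infinity. For closed surfaces, more precise statements of this kind are due to Dumas \cite{dumas1,dumas2}.

\begin{lemma}\label{infinity}
Let $X\in\T$ and $\sigma_j=\Gr_{\lambda_j}Y_j\in E_X$, and suppose $\varphi_j=\sigma_j-\sigma_F(X)\to\infty$. Then $X\in\widetilde F$. Along a subsequence $\lambda_j\to\infty$, and the complex lines spanned by $\varphi_j$ and by $q_{\lambda_j}$ converge to the same line in $U_X$.
\end{lemma}

\pf Let $\rho_j$ be the Thurston metric of $\sigma_j$ and $A_j$ its area. By (\ref{nehari}), $A_j$ is comparable to $\|\varphi_j\|_\infty$, and tends to infinity. By (G3) and the definition of extremal length, both $i(\lambda_j,\gamma)^2$ and $\ell_{Y_j}(\gamma)^2$ are at most $A_j\Ext_X(\gamma)$, for every $\gamma\in\ML$.

Using (\ref{quake}), write $Y_j=\tw_{\nu_j}Y_0$ with $\nu_j\in L$. By (\ref{estimate}), along a subsequence $\lambda_j/\sqrt{A_j}$ and $\nu_j/\sqrt{A_j}$ converge to some $\lambda,\nu\in L$. These satisfy
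\[i(\lambda,\cdot)^2\le\Ext_X,\qquad i(\nu,\cdot)^2\le\Ext_X,\qquad i(\lambda,\nu)=\lim\frac{\ell_{Y_j}(\lambda_j)}{A_j}=1 .\]
Evaluating the first inequality on the horizontal foliation of $q_\lambda$ gives $\Ext_X(\lambda)\le1$. Likewise $\Ext_X(\nu)\le1$. On the other hand, $\Ext(\lambda)+\Ext(\nu)\ge2$ on all of $\T$, by (\ref{minsky}). So $X$ is a minimum of this function, which gives $q_\nu=-q_\lambda$ and $\|q_\lambda\|_1=1$. By Lemma \ref{cone}, $X\in\widetilde F$ and $q_\lambda\in U_X$.

For every $\gamma\in\ML$ we have $\int\sqrt{\rho_j|q_\gamma|}\ge i(\lambda_j,\gamma)$. For a weighted curve this follows from (G3), by integrating along the closed leaves, and the general case follows by continuity. Taking $\gamma=\nu$, we see that the unit vectors $\sqrt{\rho_j/A_j}$ and $\sqrt{|q_\lambda|}$ in $L^2$ have inner product tending to 1. Hence $\rho_j/A_j\to|q_\lambda|$ in $L^1$.

Pass to a further subsequence along which $\varphi_j/A_j\to\varphi\ne0$. By (\ref{nehari}), $|\varphi|\le\frac32|q_\lambda|$. The meromorphic function $\varphi/q_\lambda$ is thus bounded, and so constant. $\square$

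\bigskip

\noindent{\bf Proof of Theorem C.} The analytic set $E$ has dimension 4, while $\T$ has dimension 3. So each non-empty fibre $E_X$ is a closed analytic subset of positive dimension in an affine space, and is therefore unbounded. By Lemma \ref{infinity}, $E$ projects into $\widetilde F$. Since $\sigma_F(Y)\in E$ for every $Y\in N'$, we get $N'\subset\widetilde F$. Both are closed connected submanifolds of real dimension 4, and hence
\[N'=\widetilde F .\]
This proves the description by length equations.

For $\lambda\in L$ we now know that $\gr_\lambda$ maps $\widetilde F$ into itself. By (G2) and invariance of domain, it does so bijectively. Fix $X\in\widetilde F$. The map $E_X\to U_X$ given by $\Gr_\lambda Y\mapsto q_\lambda$ is then a continuous bijection. It is proper by Lemma \ref{infinity}, so it is a homeomorphism.

For $\sigma\in E_X$, write $\sigma-\sigma_F(X)=u+w$, with $u\in U_X$ and $w\in W_X$. By Lemma \ref{infinity}, $\|w\|=o(\|u\|)$ at infinity. So $u:E_X\to U_X$ is a proper holomorphic map, and thus a finite branched covering. The regular part of $E_X\cong\RR^4$ is connected, so the number of sheets is the absolute value of the topological degree.

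To find this degree, use the homeomorphism above to regard $u$ as a self-map $q\mapsto u(q)$ of $U_X\cong\CC^2$. By Lemma \ref{infinity}, the angle between the lines $\CC u(q)$ and $\CC q$ tends to zero at infinity. On a large sphere, $u$ is therefore homotopic in $U_X-\{0\}$ to a map $q\mapsto\theta(q)\,q$, with $\theta:S^3\to\CC^*$. Every such $\theta$ is null-homotopic, so the degree is 1.

Thus $w$ is an entire function of $u$, of sublinear growth. It is constant by Liouville's theorem, and the constant is zero because $\sigma_F(X)\in E_X$. We have shown that $E=\sigma_F+U$.

Since $E$ is complex analytic, $\sigma_F$ defines a holomorphic section of $\Proj|_{\widetilde F}/U$. So the derivatives $\bar\partial\sigma_F$ along $\widetilde F$ take values in $U$. By (\ref{dbar}) these values span $V$. Hence $V=U$, which is a holomorphic subbundle, and $\widetilde F$ is totally geodesic by Lemma \ref{split}. $\square$

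\end{document}
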